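\documentclass[12pt]{amsart}
\usepackage{amssymb,amsfonts,amsmath}
\usepackage{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\tmop}[1]{\ensuremath{\operatorname{#1}}}
\numberwithin{equation}{section}

\begin{document}

\title[Zeros of modular forms without QUE]{Small scale distribution of zeros of modular forms without Quantum Unique Ergodicity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Lester, Matom\"aki and Radziwi\l\l{} proved that the zeros of a Hecke cusp form of large weight $k$ equidistribute in hyperbolic balls whose radius is a small power of $1/\log k$. We give a short proof which makes no use of mass equidistribution, spectral theory or the $L$-functions attached to the form. We construct a Fourier coefficient that is larger than all of its near neighbors put together. This bounds the form from below at a well spread set of points, and the sub-mean value inequality then locates the zeros. The argument reaches radii as small as $(\log k)^{-1/2+\varepsilon}$.
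\end{abstract}

\maketitle

\section{Introduction}
By the valence formula, a nonzero modular form of weight $k$ for $\tmop{SL}_2(\mathbb Z)$ has $k/12$ zeros, counted with the usual weights and including the cusp. The formula does not say where they lie in the fundamental domain
$\mathcal F=\{z\in\mathbb H: -1/2\le \tmop{Re}(z)<1/2,\ |z|\ge 1\}$.
Those of the Eisenstein series, for example, are confined to the unit circle \cite{RaS}. For Hecke cusp forms Rudnick \cite{R} showed that Quantum Unique Ergodicity (QUE) forces the zeros to equidistribute as $k\to\infty$, and QUE for these forms was later proved by Holowinsky and Soundararajan \cite{HS}.

Lester, Matom\"aki and Radziwi\l\l{} \cite{LMR} extended Rudnick's theorem to shrinking balls. Their proof has two parts. The first is an effective passage from mass to zeros, based on Cartan's lemma. The second is an effective form of QUE, which calls on Watson's triple product formula, the spectral decomposition, weak subconvexity, lower bounds for $L(1,\tmop{sym}^2 f)$ and sieve bounds for shifted convolution sums. To our knowledge every earlier proof that the zeros of all Hecke cusp forms equidistribute, even at a fixed scale, passes through QUE. The purpose of this paper is to give a direct proof.

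\subsection{Zeros in shrinking hyperbolic balls}
We write $B(z_0,r)$ for the hyperbolic ball with center $z_0$ and radius $r$, and $\varrho_f$ for the zeros of $f$, repeated according to multiplicity.

\begin{theorem}\label{thm:zeros}
Fix $0<\alpha<1/2$ and $Y>1$. Let $f$ be a Hecke cusp form of weight $k$, and let $B(z_0,r)\subset\mathcal F$ with $\tmop{Im}(z_0)\le Y$ and $r\ge(\log k)^{-\alpha}$. Then, as $k\to\infty$,
\[
\frac{\#\{\varrho_f\in B(z_0,r)\}}{\#\{\varrho_f\in\mathcal F\}}
=\frac3\pi\iint_{B(z_0,r)}\frac{dx\,dy}{y^2}+O_{\alpha,Y}\big(r(\log k)^{-\alpha}\big).
\]
\end{theorem}

Theorem 1.1 of \cite{LMR} is the case $\alpha=\delta/2-\varepsilon$ with $\delta=\frac17(31/2-4\sqrt{15})=0.001152\ldots$, so we recover that theorem with $\delta$ replaced by $1$.\footnote{We quote \cite{LMR} from its arXiv version. Huang \cite{Hu} has pointed out a small correction to the numerical optimization in that paper. It has no bearing on the present argument.} For $\alpha<1/6$ all our constants are effectively computable. We do not reprove the results of \cite{LMR} on the distribution of mass, or on zeros high in the cusp.

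\subsection{Lower bounds and dominant Fourier coefficients}
It was observed in \cite{LMR} that a weak lower bound for $f$ on small sets could take the place of QUE, but no way of exploiting this was found there. We prove such a bound directly. Put $\kappa=(k-1)/2$ and $e(x)=\exp(2\pi ix)$, normalize the first Fourier coefficient of $f$ to be one, and write
\[
f(z)=\sum_{n\ge1}\lambda_f(n)n^{\kappa}e(nz),\qquad
F(z)=\Big(\frac{2\pi y}{\kappa}\Big)^{\kappa}e^{\kappa}f(z),\qquad z=x+iy.
\]

\begin{theorem}\label{thm:lower}
Fix $0<\alpha<1/2$ and $Y>1$, and let $k\ge k_0(\alpha,Y)$. For every $z$ with $1/2\le\tmop{Im}(z)\le Y$ there is a point $w$ such that
\[
|w-z|\le(\log k)^{-\alpha}\qquad\text{and}\qquad |F(w)|\ge\tfrac14 .
\]
\end{theorem}

Ghosh and Sarnak \cite{GS} showed that at height $y=\kappa/(2\pi m)$ the form is well approximated by its $m$th Fourier term, provided that $y$ exceeds a large multiple of $\sqrt{k\log k}$. At bounded height about $\sqrt k$ terms compete. However, averaging against $e(-mx)$ over a horizontal segment of length $\eta$ leaves essentially only the terms within about $1/\eta$ of $m$. It is therefore enough to make one coefficient dominate these few neighbors.

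\begin{theorem}\label{thm:peak}
Fix $0<\beta<1/2$, let $X\ge X_0(\beta)$ and put $L=\log X$. For every Hecke cusp form $f$, of any weight, there is an integer $m\in[X,X+3X/L]$ such that $|\lambda_f(m)|\ge\frac12$,
\begin{equation}\label{eq:near}
\sum_{0<|h|\le L^{\beta}}|\lambda_f(m+h)|\le\tfrac14|\lambda_f(m)|
\end{equation}
and
\begin{equation}\label{eq:far}
\sum_{0<|h|\le L^{3}}|\lambda_f(m+h)|\le L^{300}.
\end{equation}
\end{theorem}

The reason is that the Hecke relations prevent $|\lambda_f(p)|$ and $|\lambda_f(p^2)|$ from both being close to $1$. Each prime can thus be used either to enlarge $|\lambda_f(m)|$ or to shrink some $|\lambda_f(m+h)|$, and the Chinese remainder theorem lets us use many primes at once.

Bilu, Deshouillers, Gun and Luca \cite{BDGL} used congruence conditions in a similar way to order consecutive values of $|\lambda_f(n)|$. In their work the form and the number of shifts are fixed, and the Sato--Tate law is an input. We need $X\asymp k$, where that law is not available. As a substitute we use the identity $\lambda_f(p)^2-\lambda_f(p^2)=1$, a device familiar from amplification \cite{IS} and from work on real zeros \cite{GS,Ma}.

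Beyond elementary facts, the proofs rely on the valence formula, the Hecke relations, Deligne's bound and the classical prime number theorem for arithmetic progressions. In Section 2 we deduce Theorems \ref{thm:zeros} and \ref{thm:lower} from Theorem \ref{thm:peak}, which is proved in Section 3.

\section{Zeros of cusp forms in small balls}
In this section $k$ is large, $\eta=(\log k)^{-\alpha}$, and implied constants may depend on $\alpha$ and $Y$. The Euclidean disk with center $z$ and radius $R$ is denoted by $D_R(z)$. The Fourier expansion of $f$ reads
\begin{equation}\label{eq:fourier}
F(x+iy)=\sum_{n\ge1}\lambda_f(n)\,W\Big(\frac{2\pi ny}{\kappa}\Big)e(nx),
\qquad W(t)=(te^{1-t})^{\kappa}.
\end{equation}
Note that $W(1)=1$ and $0\le W(t)\le te^{1-t}\le1$ for $t>0$. Deligne's bound \cite{De} states that $|\lambda_f(n)|\le\tau(n)$, where $\tau$ is the divisor function. Hence for $y\ge1/4$, with $s=2\pi y/\kappa$,
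\begin{equation}\label{eq:upper}
|F(z)|\le\sum_{n\ge1}|\lambda_f(n)|W(ns)\ll s\sum_{n\ge1}n^2e^{-ns}\ll s^{-2}\ll k^2 .
\end{equation}

The passage from upper and lower bounds to zeros is known potential theory. In qualitative form it appears in \cite{SZ,R}. The quantitative argument below is a version of the one given by Benatar, Borichev and Sodin \cite[Proposition 1]{BBS} for entire functions. The possibility of such a sharpening was already noted in \cite{LMR}.

\begin{proof}[Proof of Theorem \ref{thm:zeros}]
By \eqref{eq:upper}, the function $u=\log(k^3/|F|)$ is nonnegative for $y\ge1/4$. Given $z$ with $1/2\le\tmop{Im}(z)\le Y+2$, take $w$ as in Theorem \ref{thm:lower}, applied with $Y+2$ in place of $Y$. The mean of $\log|f|$ over $D_{2\eta}(w)$ is at least $\log|f(w)|$, by subharmonicity. The mean of $\log y$ is $\log\tmop{Im}(w)+O(\eta^2)$, since the linear term of its Taylor expansion averages to zero. So the mean of $u$ is at most $u(w)+O(k\eta^2)\ll k\eta^2$. As $u\ge0$ and $D_\eta(z)\subset D_{2\eta}(w)$, we obtain
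\begin{equation}\label{eq:L1}
\iint_{D_\eta(z)}|u|\,dx\,dy\ll k\eta^4 .
\end{equation}
Let $\nabla^2=\partial_x^2+\partial_y^2$. In the sense of distributions, $\frac1{2\pi}\nabla^2\log|f|$ is the counting measure of the zeros, and $\nabla^2\log y=-y^{-2}$. Thus for $\phi\in C_c^\infty(\mathbb H)$
\begin{equation}\label{eq:green}
\sum_{\varrho_f}\phi(\varrho_f)=\frac{\kappa}{2\pi}\iint\phi\,\frac{dx\,dy}{y^2}-\frac1{2\pi}\iint u\,\nabla^2\phi\,dx\,dy .
\end{equation}

Let $D$ be a Euclidean disk of radius $R>\eta/2$ inside the strip $2/3\le y\le Y+1$, and let $\mathcal A$ be the set of points within distance $\eta$ of its boundary. Mollifying the indicator functions of the concentric disks of radii $R\pm\eta/2$ gives smooth functions $0\le\phi^-\le 1_D\le\phi^+\le1$ that agree with $1_D$ outside $\mathcal A$ and satisfy $\nabla^2\phi^\pm\ll\eta^{-2}$. We can cover $\mathcal A$ by $O(R/\eta)$ disks of radius $\eta$. By \eqref{eq:L1}, the last integral in \eqref{eq:green} for $\phi=\phi^\pm$ is
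\[
\ll (R/\eta)\cdot k\eta^4\cdot\eta^{-2}=kR\eta .
\]
Replacing $\phi^\pm$ by $1_D$ in the first integral also costs $O(kR\eta)$. Therefore
\begin{equation}\label{eq:count}
\#\{\varrho_f\in D\}=\frac{k-1}{12}\cdot\frac3\pi\iint_D\frac{dx\,dy}{y^2}+O(kR\eta).
\end{equation}

The ball $B(z_0,r)\subset\mathcal F$ is a Euclidean disk of radius $R=\tmop{Im}(z_0)\sinh r\le1/2$. So $\eta/2<R\ll r\ll1$, and \eqref{eq:count} evaluates the numerator in the theorem with error $O(kr\eta)$. For the denominator, cover the arc $|z|=1$ of $\mathcal F$ by $O(1/\eta)$ disks of radius $\eta$. By \eqref{eq:count} the arc carries $O(k\eta)$ zeros. However these are weighted, the valence formula gives $\#\{\varrho_f\in\mathcal F\}=\frac{k-1}{12}(1+O(\eta))$, because the zero of $f$ at the cusp is simple. The theorem follows on dividing.
\end{proof}

\subsection{Proof of Theorem \ref{thm:lower}}
We average with a classical kernel (compare Ingham \cite{In}). Let $\sigma$ be the law of $\frac1{2\pi}\sum_{j\ge1}U_j/j^2$, where the $U_j$ are independent and uniform on $[-1,1]$. This is a probability measure on $[-\frac12,\frac12]$, and
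\begin{equation}\label{eq:kernel}
\widehat\sigma(\xi):=\int e(\xi v)\,d\sigma(v)=\prod_{j\ge1}\frac{\sin(\xi/j^2)}{\xi/j^2}\ll\exp\big(-\tfrac13|\xi|^{1/2}\big).
\end{equation}
Indeed, every factor has modulus at most $1$, and those with $j^2\le|\xi|/2$ have modulus at most $\frac12$.

Let $z=x+iy$. Apply Theorem \ref{thm:peak} with $\beta=\alpha/2+1/4>\alpha$ and $X=\kappa/(2\pi y)$, so that $L=\log k+O(1)$. For the resulting integer $m$ set $y_m=\kappa/(2\pi m)$. Then $|y_m-y|\le3Y/L\le\eta/2$, so the points $w_v=x+\eta v+iy_m$ with $|v|\le\frac12$ lie within $\eta$ of $z$. By \eqref{eq:fourier},
\[
\int F(w_v)\,e\big(-m(x+\eta v)\big)\,d\sigma(v)
=\sum_{h>-m}\lambda_f(m+h)\,W\Big(1+\frac hm\Big)e(hx)\,\widehat\sigma(\eta h).
\]
The term $h=0$ equals $\lambda_f(m)$. By \eqref{eq:near}, the terms with $0<|h|\le L^\beta$ contribute at most $\frac14|\lambda_f(m)|$ in absolute value. For the remaining terms we use \eqref{eq:kernel}, together with \eqref{eq:far} when $|h|\le L^3$ and \eqref{eq:upper} when $|h|>L^3$. They contribute
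\[
\ll L^{300}\exp\big(-\tfrac13(\eta L^\beta)^{1/2}\big)+k^2\exp\big(-\tfrac13(\eta L^3)^{1/2}\big)=o(1),
\]
since $\eta L^\beta\gg L^{\beta-\alpha}$ and $\eta L^3\ge L^{5/2}$. The integral therefore has modulus at least $\frac34|\lambda_f(m)|-o(1)\ge\frac38-o(1)$. Hence $|F(w_v)|\ge\frac14$ for some $v$. \qed

\section{A dominant Fourier coefficient}
Write $\lambda=\lambda_f$. All that we use about this function is that it is real and multiplicative, that $|\lambda(n)|\le\tau(n)$, and that for every prime $p$
\[
\lambda(p^2)=\lambda(p)^2-1,\qquad\lambda(p^3)=\lambda(p)\big(\lambda(p)^2-2\big).
\]
In particular, no constant below depends on $f$.

\begin{lemma}\label{lem:hecke}
For each prime $p$, either $\lambda(p^2)\ge\frac43$, or $|\lambda(p^{a})|\le\frac34$ for some $a=a_p\in\{1,2,3\}$.
\end{lemma}
\begin{proof}
If $\lambda(p^2)<\frac43$ then $s=\lambda(p)^2<\frac73$. Take $a=1$ if $s\le\frac12$, take $a=2$ if $\frac12<s\le\frac53$, and take $a=3$ if $\frac53<s<\frac73$.
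\end{proof}

We quote the prime number theorem for progressions in the following form.

\begin{lemma}[Chapters 14, 20 and 22 of \cite{Da}]\label{lem:pnt}
There is an absolute constant $c>0$ such that, for $(a,q)=1$, the estimate
\[
\pi(x;q,a)=\frac{\tmop{li}(x)}{\varphi(q)}+O\big(xe^{-c\sqrt{\log x}}\big)
\]
holds in each of the following ranges.
\begin{itemize}
\item[(i)] $q\le(\log x)^A$ for any fixed $A$. The implied constant depends on $A$, and is effective if $A<1$.
\item[(ii)] $X^{1/3}\le x\le X$, $q\le\exp(\sqrt{\log X})$ and $p_0\nmid q$, where $X$ is large and $p_0$ is a prime depending only on $X$. The implied constant is absolute and effective.
\end{itemize}
\end{lemma}

Part (i) is the Siegel--Walfisz theorem. Part (ii) is Page's theorem, with $p_0$ a prime factor of the conductor of the one possible exceptional primitive character of conductor at most $\exp(\sqrt{\log X})$.

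We also need two known elementary estimates. The first is an inequality of the type due to van der Corput \cite{vdC} and Landreau \cite{La}.

\begin{lemma}\label{lem:divisor}
\textup{(i)} If $1\le n\le M^4$, then $\tau(n)\le8\sum_{q\mid n,\ q\le M}\tau(q)^7$.

\textup{(ii)} If $h\ne0$, then $x^2+h\equiv0\pmod q$ has at most $2|h|^{1/2}\tau(q)$ solutions modulo $q$.
\end{lemma}
\begin{proof}
(i) At most three prime factors of $n$, counted with multiplicity, exceed $M$. List the others, and repeatedly replace two entries by their product whenever that product is at most $M$. At the end any two entries have product greater than $M$, so at most seven remain. Now use $\tau(ab)\le\tau(a)\tau(b)$.

(ii) Fix a solution $x_0$. If $x$ is any solution and $g=(q,x-x_0)$, then $x\equiv x_0\pmod g$ and $x\equiv-x_0\pmod{q/g}$. For a given $g\mid q$ this leaves at most $v=(g,q/g)$ classes modulo $q$. Moreover $v\mid2x_0$ and $v^2\mid q\mid x_0^2+h$, so $v^2\mid4h$.
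\end{proof}

\subsection{Proof of Theorem \ref{thm:peak}}
Let $X$ be large in terms of $\beta$, and put
\[
H=L^\beta,\qquad J=\lceil(\log L)^2\rceil,\qquad Z=\exp\big(L^{1/4-\beta/2}\big).
\]
Note that $Z$ exceeds any fixed power of $L$.

\medskip\noindent\emph{Step 1: Assigning primes to the shifts.}
For $0<|h|\le H$, Lemma \ref{lem:pnt}(i) gives $\gg Z/(H\log Z)$ primes $p\equiv1\pmod{4|h|}$ in $(Z,2Z]$. We can therefore choose a set $\mathcal P_h$ of $J$ such primes for each $h$, so that these sets are disjoint and avoid $p_0$. By quadratic reciprocity, $-h$ is a nonzero square modulo every $p\in\mathcal P_h$.

Call a chosen prime \emph{heavy} if $\lambda(p^2)\ge\frac43$ and \emph{light} otherwise. With $a_p$ as in Lemma \ref{lem:hecke}, set
\[
b=\prod_{p\text{ heavy}}p,\qquad Q=\prod_{p\text{ light}}p^4,\qquad
S_h=\prod_{\substack{p\in\mathcal P_h\\ p\text{ light}}}p^{a_p},
\]
and put $S_h=1$ for $|h|>H$. Then
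\begin{equation}\label{eq:size}
\log(bQ)\ll HJ\log Z=o(\sqrt L).
\end{equation}
Clearly $\lambda(b^2)\ge1$ and $|\lambda(S_h)|\le1$. Each prime in $\mathcal P_h$ contributes either a factor at least $\frac43$ to $\lambda(b^2)$ or a factor at most $\frac34$ to $|\lambda(S_h)|$. Hence
\begin{equation}\label{eq:gain}
|\lambda(S_h)|\le(3/4)^J\lambda(b^2)\qquad(0<|h|\le H).
\end{equation}

By Hensel's lemma and the Chinese remainder theorem there is an integer $t$, coprime to $Q$, such that
\[
b^2t^2+h\equiv p^{a_p}\pmod{p^4}\qquad\text{for all $0<|h|\le H$ and all light $p\in\mathcal P_h$.}
\]
Suppose that an integer $m$ satisfies
\begin{equation}\label{eq:class}
X\le m\le X+3X/L,\qquad b\mid m,\qquad m\equiv b^2t^2\pmod Q.
\end{equation}
We claim that, for $0<|h|\le L^3$, the number $(m+h)/S_h$ is an integer coprime to $bQ$. A light prime $p\in\mathcal P_h$ divides $m+h$ to the exact power $a_p$. Modulo a light prime in $\mathcal P_{h'}$ with $h'\ne h$ we have $m+h\equiv h-h'$, and modulo a heavy prime we have $m+h\equiv h$. Neither residue vanishes, since these primes exceed $Z>2L^3$. This proves the claim.

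\medskip\noindent\emph{Step 2: Many candidates for $m$.}
Let $T=\sqrt X/b$, and let $\mathcal N$ be the set of integers $n\equiv t\pmod Q$ in $(T,T+T/L]$. By \eqref{eq:size}, its cardinality $N$ satisfies $N\sim T/(QL)=X^{1/2-o(1)}$. By Lemma \ref{lem:pnt}(ii) and \eqref{eq:size}, the number of primes in $\mathcal N$ is at least
\[
\frac{T}{QL^2}-O\big(Te^{-c\sqrt{L/3}}\big)\gg\frac NL .
\]
We define a set $\mathcal L$ of these primes and a polynomial $P$ as follows.
\begin{itemize}
\item[1)] If at least half of the primes $\ell\in\mathcal N$ have $\lambda(\ell)^2\le\frac12$, let $\mathcal L$ consist of them and put $P(n)=b^2n^2$. Here $|\lambda(\ell^2)|\ge\frac12$ for $\ell\in\mathcal L$.
\item[2)] Otherwise fix a prime $\ell_0\in\mathcal N$ with $\lambda(\ell_0)^2>\frac12$, let $\mathcal L$ consist of the other such primes, and put $P(n)=b^2\ell_0n$. Here $|\lambda(\ell_0\ell)|\ge\frac12$ for $\ell\in\mathcal L$.
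\end{itemize}
In both cases $\#\mathcal L\gg N/L$, and $m=P(n)$ satisfies \eqref{eq:class} for every $n\in\mathcal N$. The primes in $\mathcal N$ exceed $2Z$ and so do not divide $b$. Thus
\begin{equation}\label{eq:large}
|\lambda(P(\ell))|\ge\tfrac12\lambda(b^2)\ge\tfrac12\qquad(\ell\in\mathcal L).
\end{equation}

\medskip\noindent\emph{Step 3: Choosing a candidate.}
For $n\in\mathcal N$ and $0<|h|\le L^3$ put $R_h(n)=(P(n)+h)/S_h$. By Step 1 this is a positive integer, at most $2X$ and coprime to $bQ$. Let $M=(2X)^{1/4}$, so that $M<\min(N,T)$, and let $q\le M$ be coprime to $bQ$. Each class modulo $q$ contains at most $2N/q$ elements of $\mathcal N$. The congruence $P(x)+h\equiv0\pmod q$ has at most $2|h|^{1/2}\tau(q)$ solutions: in case 1) this follows from Lemma \ref{lem:divisor}(ii), and in case 2) there is exactly one solution. Lemma \ref{lem:divisor}(i) now gives
\[
\sum_{n\in\mathcal N}\tau(R_h(n))\ll N|h|^{1/2}\sum_{q\le M}\frac{\tau(q)^8}{q}\ll N|h|^{1/2}L^{256}.
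\]
Summing over $h$ gives a total of $O(NL^{261})$. Since $\#\mathcal L\gg N/L$, some $\ell\in\mathcal L$ satisfies
\begin{equation}\label{eq:choice}
\sum_{0<|h|\le L^3}\tau(R_h(\ell))\le L^{300}.
\end{equation}

Take $m=P(\ell)$. Then $|\lambda(m)|\ge\frac12$ by \eqref{eq:large}. As $S_h$ and $R_h(\ell)$ are coprime,
\[
|\lambda(m+h)|\le|\lambda(S_h)|\,\tau(R_h(\ell)).
\]
Hence \eqref{eq:far} follows from \eqref{eq:choice}. Finally, \eqref{eq:gain}, \eqref{eq:large} and \eqref{eq:choice} give
\[
\sum_{0<|h|\le H}|\lambda(m+h)|\le2\,(3/4)^JL^{300}\,|\lambda(m)|\le\tfrac14|\lambda(m)|,
\]
because $J\ge(\log L)^2$. This is \eqref{eq:near}. \qed

\medskip
The only possibly ineffective step was the use of Lemma \ref{lem:pnt}(i) in Step 1. If $\beta<1/6$ then $4H\le(\log Z)^A$ for some $A<1$, so $X_0(\beta)$ is effective. The proof of Theorem \ref{thm:lower} works with any fixed $\beta\in(\alpha,1/2)$, so Theorems \ref{thm:zeros} and \ref{thm:lower} are effective for $\alpha<1/6$.

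\end{document}
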